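\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[subsubsection]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
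\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}

\title[Associated varieties beyond quasi-lisse levels]{Associated varieties of affine vertex algebras\\ beyond quasi-lisse levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a simple Lie algebra and let $k+h^\vee$ be a positive rational number. We show that the associated variety of the simple affine vertex algebra $L_k(\g)$ is the closure of $G\cdot(\fz(\fl)+X')$. Here $\fl$ is a Levi subalgebra, unique up to conjugacy, and $X'$ is the associated variety of a quasi-lisse simple affine vertex algebra of $[\fl,\fl]$.

We identify $\fl$ when $\g=\fsl_n$. This determines the associated variety of $L_k(\fsl_n)$ for all $n$ and $k$, and proves the conjecture of Shan, Yan and Zhao in type $A$. The main tool is the tensor category of $C_1$-cofinite $L_k(\g)$-modules.
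\end{abstract}

\maketitle

\section{Introduction}

\subsection{Associated varieties of affine vertex algebras}
Let $\g$ be a simple Lie algebra with adjoint group $G$ and dual Coxeter number $h^\vee$. The associated variety of $L_k(\g)$ is a closed $G$-stable cone in $\g$. At the critical level it is the nilpotent cone. At any other level it is all of $\g$, unless $k+h^\vee=p/q$ for coprime positive integers $p,q$ \cite{GK}. At admissible levels it is the closure of a nilpotent orbit \cite{Ar}.

The remaining levels are less well understood. Arakawa and Moreau \cite{AM} found that $L_{-1}(\fsl_n)$ and $L_{-m}(\fsl_{2m})$ give closures of sheets. They also conjectured that associated varieties of simple vertex operator algebras are equidimensional. The case of $\fsl_3$ and further families were treated in \cite{JS,AFK}. For simply-laced $\g$, Shan, Yan and Zhao \cite{SYZ1,SYZ2} then conjectured a general answer: the closure of a generalized sheet $G\cdot(\fz(\fl)+\mathbb{O})$. In their conjecture $\fl$ is the Bala--Carter Levi subalgebra of the largest nilpotent orbit on which $(\ad x)^{2p}=0$, and $\mathbb{O}$ is a nilpotent orbit of $\fl$ depending on $q$.

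The closest result to ours is that of Adamovi\'c, Dai and Sun \cite{ADS}. They classified the levels at which $L_k(\g)$ is quasi-lisse, that is, at which the variety consists of nilpotent elements. At those levels they computed the variety in rank at most six and for $E_7$ and $E_8$. They also proved that the center of a maximal Levi subalgebra lies in the variety exactly when the corresponding Wakimoto homomorphism factors through $L_k(\g)$. Their work does not determine the variety at the other levels, even for $\fsl_n$.

\subsection{Main results}
We prove that for every $\g$ and every $k+h^\vee\in\QQ_{>0}$ there is a Levi subalgebra $\fl=\fz(\fl)\oplus\fl'$, unique up to conjugacy, with the following two properties (Theorem \ref{main}). The simple affine vertex algebra $L_{\fl'}$ of $\fl'$ with the same shifted form is quasi-lisse, and
\[
X_{L_k(\g)}=\ov{G\cdot\big(\fz(\fl)+X_{L_{\fl'}}\big)}.
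\]
Thus only one family of semisimple elements occurs, and there are no additional components.

We then show that $\fl$ maximizes a numerical invariant defined by the growth of characters (Proposition \ref{growth}). For $\fsl_n$ this identifies $\fl$. Write $k+n=p/q$ and $n=ap+b$ with $0\le b<p$. Then $X_{L_k(\fsl_n)}$ is the closure of the set of traceless matrices conjugate to
\[
\operatorname{diag}(t_1+N_1,\dots,t_a+N_a,\,t_0+N_0),\qquad t_i\in\CC,\quad N_i^q=0,
\]
with $a$ blocks of size $p$ and one block of size $b$ (Theorem \ref{typeA}). This is the variety predicted by Shan, Yan and Zhao.

\subsection{Applications}
The main results have the following consequences.
\begin{enumerate}
\item The associated variety of $L_k(\fsl_n)$ is irreducible at every level. In other types, the Arakawa--Moreau conjecture for $L_k(\g)$ reduces to the quasi-lisse levels.
\item We determine all nilpotent $f$ for which the Hamiltonian reduction $H_f(L_k(\fsl_n))$ is nonzero (Corollary \ref{reduction}).
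\item We obtain the variety at all non-quasi-lisse levels of $G_2$, and for seven families of levels in type $E$ (Section \ref{examples}).
\end{enumerate}

\subsection{The role of the tensor category}
Our approach comes from the work of Creutzig and Yang \cite{CY}. They construct tensor products at non-admissible levels by comparing $C_1$-cofinite modules with finite length modules. They also control ordinary modules by passing through an exact Hamiltonian reduction to a $C_2$-cofinite $W$-algebra. We apply these two ideas to the associated variety, in three steps.

First, the category of $C_1$-cofinite modules is semisimple. McRae has announced this result \cite{M}; we include a short proof based on \cite{H,EP}. Semisimplicity forces the variety, near each semisimple point, to be modelled on that of the \emph{simple} affine vertex algebra of the centralizer. Second, a nilpotent component would give a $C_2$-cofinite $W$-algebra, and this is possible only if there are finitely many simple ordinary modules. Third, two different minimal Levi subalgebras would give the fusion graph too many ends. This last step adapts an idea from Hopf's theory of ends of groups \cite{Ho}.

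\subsection{Outlook}
We do not prove the conjecture of Shan, Yan and Zhao in full in types $D$ and $E$. Our results reduce it to two questions about quasi-lisse algebras at non-admissible levels: their associated varieties, and the growth of their characters. The growth enters through the identification of $\fl$, which we carry out only when all the competing Levi subalgebras have admissible levels.

\section{Affine vertex operator algebras}

\subsection{Preliminaries}
Since we pass to Levi subalgebras, we allow $\g$ to be semisimple, possibly zero. Fix an invariant form $\kappa$ whose restriction to each simple ideal is a positive rational multiple of the Killing form $\mathrm{Kil}$. Let $V_\g$ be the universal affine vertex operator algebra of the form $\kappa-\frac12\mathrm{Kil}$, let $N$ be its maximal ideal, and put $L_\g=V_\g/N$.

If $\g$ is simple and $\kappa$ is $k+h^\vee$ times the normalized form, then $L_\g=L_k(\g)$. In general $L_\g$ is a tensor product of such algebras. It is self-contragredient.

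We use $\kappa$ to identify $\g$ with $\g^*$ and a Cartan subalgebra $\h$ with $\h^*$. We write $(\cdot,\cdot)$ for the form and $|\cdot|$ for the norm on $\h_\RR$. Put $J_m=J\otimes t^m$ and $\widehat\g_-=t^{-1}\g[t^{-1}]$.

For a dominant integral weight $\lambda$, let $E^\lambda$ be the simple $\g$-module, $V(\lambda)$ the generalized Verma module, and $L(\lambda)$ its simple quotient. Their lowest conformal weight is $h_\lambda=\frac12(\lambda,\lambda+2\rho)$, which is positive for $\lambda\ne0$. Let $\Lambda$ be the set of $\lambda$ for which $L(\lambda)$ is an $L_\g$-module.

A Levi subalgebra decomposes as $\fl=\fz(\fl)\oplus\fl'$ with $\fl'=[\fl,\fl]$. We always give $\fl'$ the restriction of $\kappa$. We write $y'$ for the component of $y\in\fl$ in $\fl'$, and set
\[
\fl^\circ=\{y\in\fl : \ad y\text{ is invertible on }\g/\fl\}.
\]

\subsection{Associated varieties and Hamiltonian reduction}
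For a $V_\g$-module $M$ we have $C_2(M)=\sum_{m\ge2}\g_{-m}M$. The associated variety $X_M\subset\g$ is the support of $M/C_2(M)$ over $V_\g/C_2(V_\g)=S(\g)$.

A point $x\in\g$ defines a functional $\varphi_x:V_\g\to S(\g)\to\CC$. For an ideal $I$, we have $x\in X_{V_\g/I}$ if and only if $\varphi_x(I)=0$. Write $X_\g=X_{L_\g}$. It is a closed $G$-stable cone, so it contains the semisimple parts of its elements. The algebra $L_\g$ is quasi-lisse if and only if $X_\g$ consists of nilpotent elements \cite{AK}.

Let $f$ be nilpotent, with Slodowy slice $S_f$ and Hamiltonian reduction functor $H_f$ for the Dynkin grading. We choose the grading element $x_f\in\h$ to be dominant.

\begin{theorem}[\cite{Ar}]\label{DS}
Let $\g$ be simple.
\begin{enumerate}
\item $H_f$ is exact on ordinary $V_\g$-modules.
\item For a finitely generated ordinary module $M$, we have $X_{H_f(M)}=X_M\cap S_f$, and $H_f(M)\ne0$ if and only if $f\in X_M$.
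\item The conformal weights of $H_f(V(\lambda))$ are at least $h_\lambda-(\lambda,x_f)$.
\end{enumerate}
\end{theorem}

Part (3) is read off from the Euler--Poincar\'e character \cite{KRW}, since the other cohomology groups vanish.

\subsection{Parabolic Wakimoto modules}\label{wak}
Let $\fp=\fl\oplus\fn$ be a standard parabolic subalgebra, and let $\Delta(\fn)$ be the set of roots of $\fn$. Let $D$ be the $\beta\gamma$-system with generators $\gamma^\alpha$ and $\beta_\alpha$ for $\alpha\in\Delta(\fn)$. These have conformal weights $0$ and $1$, and $\h$-weights $-\alpha$ and $\alpha$. Let $\pi$ be the Heisenberg algebra of $(\fz(\fl),\kappa)$, and put $T=D\otimes\pi\otimes V_{\fl'}$.

For $\zeta\in\fz(\fl)$ and a nonzero quotient $Q$ of $V_{\fl'}$, we have the $T$-module
\[
W(\zeta,Q)=D\otimes\pi_\zeta\otimes Q,
\]
where $\pi_\zeta$ is the Fock module. We denote its generating vector by $v_\zeta$. The \emph{level} is the grading of $W(\zeta,Q)$ in which $v_\zeta$ has degree zero.

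There is a homomorphism $\Phi:V_\g\to T$ with the following properties; see \cite[Thm.~6.3.1]{Fr} and \cite{dBF}.
\begin{itemize}
\item[(W1)] $\Phi$ preserves both gradings and sends the Sugawara vector to a conformal vector of $T$. The vector $v_\zeta$ is a highest weight vector of weight $\zeta$, and $L_0$ acts on level $m$ by $h_\zeta+m$.
\item[(W2)] The induced map $\operatorname{Spec}T/C_2(T)=T^*\fn\times\fl\to\g$ sends $(0,y)$ to $y$. Its differential at $(0,y)$ is invertible if $y\in\fl^\circ$.
\item[(W3)] The currents of $\fn$ act only on $D$, and
\[
D=U(t^{-1}\fn[t^{-1}])\cdot\CC[\gamma^\alpha_{-m}:m\ge0].
\]
The only $\fn$-invariants in $\CC[\gamma^\alpha_0]$ are the constants. The current of $y\in\fl$ is the corresponding generator of $\pi\otimes V_{\fl'}$ plus a field of $D$.
\end{itemize}
The map in (W2) is the moment map over the big cell. In suitable coordinates its differential is $(u,\xi,w)\mapsto[u,y]+\xi+w$ on $\fn\oplus\fn^-\oplus\fl$.

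As a module over itself, $D\otimes\pi$ is simple and has only scalar endomorphisms. Hence every ideal of $T$ has the form $D\otimes\pi\otimes I$. We define
\[
Q_\fl=V_{\fl'}/I,\qquad\text{where $D\otimes\pi\otimes I$ is the ideal generated by }\Phi(N).
\]
The ideal $I$ is graded. If $Q_\fl\ne0$, then every $W(\zeta,Q_\fl)$ is an $L_\g$-module.

\section{Tensor categories of ordinary modules}
This section collects the properties of ordinary $L_\g$-modules that we need.

\subsection{Semisimplicity}
For a lower bounded module $W$ we have $C_1(W)=\widehat\g_-W$. Put $\ov W=W/C_1(W)$. This is a $\g$-module on which $L_0$ acts as half the Casimir operator.

Let $\cC$ be the category of $C_1$-cofinite grading-restricted generalized $L_\g$-modules. By Huang's theorem \cite{H}, $\cC$ is a braided monoidal category with unit $L_\g$. Its tensor product $\boxtimes$ is universal for intertwining operators.

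\begin{lemma}\label{C1}
Let $W_1,W_2\in\cC$, and let $\cY$ be a surjective intertwining operator of type $\binom{W_3}{W_1\,W_2}$ with $W_3$ lower bounded. Then $W_3\in\cC$, and $\ov{W_3}$ is a quotient of the $\g$-module $\ov{W_1}\otimes\ov{W_2}$.
\end{lemma}

\begin{proof}
The first assertion is Miyamoto's theorem \cite{Mi}; compare the proof of \cite[Thm.~3.3.4]{CY}.

Choose graded $\g$-stable complements $U_i$ of $C_1(W_i)$. Let $\varphi\in W_3'$ vanish on $C_1(W_3)$. The commutator and iterate formulas for the modes $J_{-m}$ show, by induction on weight, that $\langle\varphi,\cY(w_1,1)w_2\rangle$ is determined by its restriction to $U_1\otimes U_2$. If this functional vanishes, then $\varphi=0$ by $L_0$-conjugation and surjectivity. Thus $\ov{W_3}^{\,*}$ embeds in $(U_1\otimes U_2)^*$ as a $\g$-module.
\end{proof}

\begin{theorem}[{\cite[Thm.~1.1]{EP}}]\label{EP}
Consider a $\CC$-linear braided category with finite-dimensional morphism spaces, direct sums, split idempotents and $\End(\one)=\CC$. Let $M$ be an indecomposable object such that $\one$ is a summand of $M\otimes M_1$ for some $M_1$. If $\dim\End(M^{\otimes n})<n!$ for some $n$, then $M$ is rigid.
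\end{theorem}

\begin{theorem}\label{ss}
The category $\cC$ is semisimple and rigid. In particular, every quotient of $V(\lambda)$ that is a nonzero $L_\g$-module equals $L(\lambda)$.
\end{theorem}

\begin{proof}
All conformal weights of an object $W$ are non-negative. So the space $W_{[0]}$ is killed by $t\g[t]$, and the Casimir operator is nilpotent on it. It is therefore a trivial $\g$-module, and $\Hom(L_\g,W)=W_{[0]}$. Thus $L_\g$ is projective.

Let $M=L(\lambda)$ with $\lambda\in\Lambda$. Since $L_\g$ is simple and self-contragredient, there is a surjection $M\boxtimes M'\to L_\g$, and it splits. By Lemma \ref{C1}, the module $M^{\boxtimes n}$ is generated over $\widehat\g_-$ by at most $(\dim E^\lambda)^n$ vectors, of conformal weight $O(n^2)$. The part of $U(\widehat\g_-)$ of degree $O(n^2)$ has dimension $e^{O(n)}$. Hence $\dim\End(M^{\boxtimes n})\le e^{O(n)}$, and $M$ is rigid by Theorem \ref{EP}.

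The functor $\Hom(M,-)=\Hom(L_\g,M^*\boxtimes-)$ now preserves surjections, so $M$ is projective. If a quotient of $V(\lambda)$ is a nonzero $L_\g$-module, its surjection onto $L(\lambda)$ splits and is therefore an isomorphism.

Finally, every object of $\cC$ has a finite filtration whose factors are quotients of generalized Verma modules, by the proof of \cite[Thm.~3.3.5]{CY}. These factors are simple and projective, so the filtration splits.
\end{proof}

Thus $\cC$ is the category of finite length modules studied in \cite{CY}. Rigidity shows that a tensor product of nonzero objects is nonzero. Lemma \ref{C1} shows that
\begin{equation}\label{step}
L(\nu)\subset L(\lambda)\boxtimes L(\mu)\ \Longrightarrow\ E^\nu\subset E^\lambda\otimes E^\mu\ \Longrightarrow\ |\nu-\lambda|\le|\mu|.
\end{equation}

\subsection{Supports and graded dimensions}
We now compare the simple objects of $\cC$ with $L_\g$ itself.

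\begin{lemma}\label{compare}
The following hold.
\begin{enumerate}
\item For $\lambda\in\Lambda$ we have $X_{L(\lambda)}=X_\g$.
\item For $\lambda\in\Lambda$ and $m\ge0$ we have $\dim L(\lambda)_{(h_\lambda+m)}\le\dim E^\lambda\cdot\dim(L_\g)_{(m)}$.
\item If $\lambda_i\in\Lambda$, $|\lambda_i|\to\infty$ and $\lambda_i/|\lambda_i|\to\xi$, then $\xi\in X_\g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $M=L(\lambda)$ and $E=E^\lambda$.

(1) Clearly $X_M\subset X_\g$. Let $x\in X_\g$, and let $a\in S(\g)$ annihilate $M/C_2(M)$. We must show that $a(x)=0$.

Let $\cY$ be the canonical intertwining operator of type $\binom{L_\g}{M'\,M}$. For $w'\in E^*$ and $w\in M$ put
\[
F(w',w)=\varphi_x(\cY(w',z)w)\in z^{-2h_\lambda}\CC((z)).
\]
The restriction $F_0$ of $F$ to $E^*\otimes E$ is nonzero, since its leading coefficient is the pairing. For $m\ge1$ the commutator formula gives
\begin{equation}\label{rec}
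F(w',J_{-m}w)=\delta_{m,1}(J,x)F(w',w)-z^{-m}F(J_0w',w).
\end{equation}

Lift $a$ to a polynomial $\tilde a$ in the modes $J_{-1}$. For $w\in E$, the vector $\tilde aw$ lies in $C_2(M)$. It is therefore a sum of monomials in negative modes applied to vectors of $E$, each containing some $J_{-m}$ with $m\ge2$. Applying \eqref{rec} to both expressions gives a linear system $A(z)F_0=0$. Here $A(z)$ is a square matrix over $\CC[z^{-1}]$ with constant term $a(x)\cdot\mathrm{id}$. Since $F_0\ne0$, we have $\det A(z)=0$, and so $a(x)=0$.

(2) Give $V_\g$ and $M=U(\widehat\g_-)E$ their PBW filtrations. Then $\operatorname{gr}M$ is generated by $E$ over $S(\widehat\g_-)=\operatorname{gr}V_\g$.

Let $u\in N$ have PBW degree $d$, and let $w\in E$. Expand the normally ordered products in $u_{-1}w=0$. The terms made only of negative modes give the symbol of $u$ applied to $w$. Every other term has a non-negative mode acting on $E$, and so has degree less than $d$. Thus $\operatorname{gr}N$ annihilates $\operatorname{gr}M$, and $\operatorname{gr}M$ is a quotient of $\operatorname{gr}L_\g\otimes E$.

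(3) Let $u\in N$ have conformal weight $d$ and image $\bar u\in S^d(\g)$. The weight-preserving mode of $u$ acts on the top level of any $L(\lambda)$ through a fixed element of $U(\g)$. This element has degree at most $d$ and symbol $\bar u$ \cite{FZ}. Its matrix coefficient at the highest weight vector of $L(\lambda_i)$ is
\[
0=\bar u(\lambda_i)+O(|\lambda_i|^{d-1}).
\]
Hence $\bar u(\xi)=0$.
\end{proof}

\section{Levi subalgebras and the associated variety}
Let $\cL(\g)$ be the set of Levi subalgebras $\fl$ with $\fz(\fl)\subset X_\g$. It contains $\g$ and is stable under conjugation. We first describe $X_\g$ along the center of each member of $\cL(\g)$. We then exclude nilpotent components and show that the minimal members are conjugate.

\subsection{The local structure}\label{local}
Let $\fl$ be a standard Levi subalgebra. The proof of the next lemma is a computation with filtrations, which we give in the Appendix.

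\begin{lemma}\label{etale}
For $y\in\fl^\circ$, we have $y\in X_\g$ if and only if $y'\in X_{Q_\fl}$.
\end{lemma}

The cone $X_{Q_\fl}$ contains $0$ exactly when $Q_\fl\ne0$. So the following three conditions are equivalent:
\begin{itemize}
\item $\fl\in\cL(\g)$;
\item $Q_\fl\ne0$;
\item $X_\g$ contains a semisimple element with centralizer $\fl$.
\end{itemize}

We want to identify $Q_\fl$. Suppose that $\fl\ne\g$. Choose a dominant integral weight $\zeta_0\in\fz(\fl)$ with $(\zeta_0,\alpha)>0$ for all $\alpha\in\Delta(\fn)$. Choose a positive multiple $x$ of $\zeta_0$ such that
\[
\varepsilon:=\max_{\alpha\in\Delta(\fn)}(\alpha,x)<\tfrac12.
\]
A vector of $W(\zeta,Q)$ of level $m$ and $\h$-weight $\zeta+\nu$ is said to have \emph{depth} $m-(\nu,x)$.

Every creation operator of $T$ has positive depth, and one of level $m$ has depth at least $(1-\varepsilon)m$. So the depth spaces are finite-dimensional, and $v_\zeta$ spans depth zero. A vector of depth at most $n$ satisfies
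\begin{equation}\label{range}
m\le n/(1-\varepsilon),\qquad|\nu|=O(n).
\end{equation}
The depth is lowered by $\fn\oplus t\g[t]$, preserved by $\fl$, and raised by $t^{-1}\fp[t^{-1}]$.

\begin{lemma}\label{generate}
There is a constant $C$ with the following property. If $n\ge1$, $j\ge Cn^2$ and $\zeta=j\zeta_0$, then the $\widehat\g$-submodule of $W(\zeta,Q)$ generated by $v_\zeta$ contains every vector of depth at most $n$.
\end{lemma}

\begin{proof}
Let $K$ be the quotient by this submodule. Suppose that the least depth $r$ occurring in $K$ is at most $n$. Then $r>0$, and the finite-dimensional $\fl$-module $K_r$ is killed by $\fn\oplus t\g[t]$. It therefore contains a highest weight vector for $\widehat\g$, say of level $m$ and weight $\zeta+\nu$.

By (W1) we have $h_{\zeta+\nu}=h_\zeta+m$. Together with \eqref{range}, this gives
\[
j(\zeta_0,\nu)=m-\tfrac12(\nu,\nu+2\rho)=O(n^2).
\]
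The numbers $(\zeta_0,\nu)$, for $\nu$ in the root lattice, form a discrete group. So $(\zeta_0,\nu)=0$ if $C$ is large enough.

On the other hand, (W3) and induction on the PBW degree in $\pi_\zeta\otimes Q$ give
\[
W(\zeta,Q)=U(t^{-1}\fp[t^{-1}])\cdot\CC[\gamma^\alpha_{-m}:m\ge0]\,v_\zeta.
\]
Since $t^{-1}\fp[t^{-1}]$ raises depth, $K_r$ is spanned by the images of non-constant monomials in the $\gamma^\alpha_{-m}$. All of these have $(\zeta_0,\nu)<0$, a contradiction.
\end{proof}

\begin{prop}\label{simple}
Let $\fl\in\cL(\g)$ be standard, and let $\zeta,\zeta'\in\fz(\fl)$ be dominant integral.
\begin{enumerate}
\item The submodule of $W(\zeta,Q_\fl)$ generated by $v_\zeta$ is $L(\zeta)$. In particular $\zeta\in\Lambda$.
\item We have $Q_\fl=L_{\fl'}$. Hence $y\in\fl^\circ$ lies in $X_\g$ if and only if $y'\in X_{\fl'}$.
\item $L(\zeta+\zeta')$ is a summand of $L(\zeta)\boxtimes L(\zeta')$.
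\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\fl\ne\g$.

(1) Level zero of $W(\zeta,Q_\fl)$ is $\CC[\gamma_0^\alpha]v_\zeta$. The algebra $\fn$ acts on it locally nilpotently, with invariants $\CC v_\zeta$. So every nonzero $\g$-submodule contains $v_\zeta$, and $U(\g)v_\zeta\cong E^\zeta$. The $\widehat\g$-submodule generated by $v_\zeta$ is thus a quotient of $V(\zeta)$. It is an $L_\g$-module, so it equals $L(\zeta)$ by Theorem \ref{ss}.

(2) Suppose that $Q_\fl$ has a nonzero proper graded ideal $I$, and let $n\ge1$ be a degree in which $I$ is nonzero. Take $\zeta=j\zeta_0$ with $j\ge Cn^2$. The $\widehat\g$-submodule $D\otimes\pi_\zeta\otimes I$ of $W(\zeta,Q_\fl)$ contains a nonzero vector of depth $n$, and it does not contain $v_\zeta$. By Lemma \ref{generate} and (1), it meets $L(\zeta)$ in a nonzero proper submodule. This is impossible. So $Q_\fl$ is simple, and the second statement follows from Lemma \ref{etale}.

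(3) Tensor the Fock intertwining operator $\pi_\zeta\times\pi_{\zeta'}\to\pi_{\zeta+\zeta'}$ with the vertex operator of $D\otimes Q_\fl$, and restrict to $L(\zeta)\times L(\zeta')$. Its coefficients span a submodule of $W(\zeta+\zeta',Q_\fl)$ that contains $v_{\zeta+\zeta'}$. By Lemma \ref{C1} this submodule lies in $\cC$, so it is a quotient of $L(\zeta)\boxtimes L(\zeta')$. It contains $L(\zeta+\zeta')$ by (1), and $\cC$ is semisimple.
\end{proof}

\begin{cor}\label{trans}
Let $\fl\subset\fm$ be Levi subalgebras of $\g$. Then $\fl\in\cL(\g)$ if and only if $\fm\in\cL(\g)$ and $\fl\cap\fm'\in\cL(\fm')$. A member $\fm$ of $\cL(\g)$ is minimal if and only if $L_{\fm'}$ is quasi-lisse.
\end{cor}

\begin{proof}
We have $\fz(\fl)=\fz(\fm)\oplus(\fz(\fl)\cap\fm')$, and a general element of $\fz(\fl)$ lies in $\fm^\circ$. So Proposition \ref{simple}(2) gives the first statement. It follows that $\fm$ is minimal exactly when $X_{\fm'}$ contains no nonzero semisimple element.
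\end{proof}

\subsection{Nilpotent components}
The next argument follows \cite[Sec.~4.1]{CY}, where finiteness properties of a $W$-algebra are transferred to ordinary $L_k(\g)$-modules.

\begin{prop}\label{nilp}
If some irreducible component of $X_\g$ consists of nilpotent elements, then $L_\g$ is quasi-lisse.
\end{prop}

\begin{proof}
The variety $X_\g$ is the product of the varieties of the simple ideals, so we may assume that $\g$ is simple. The component is the closure of a nilpotent orbit $G\cdot f$. Then $f$ is an isolated point of $X_\g\cap S_f$, and the contracting $\CC^\times$-action on $S_f$ gives $X_\g\cap S_f=\{f\}$.

By Theorem \ref{DS}(2), $H_f(L_\g)$ is $C_2$-cofinite. Its Zhu algebra is therefore finite-dimensional (see \cite{DSK} for half-integer gradings). So only finitely many numbers occur as lowest conformal weights of its modules.

For every $\lambda\in\Lambda$, the module $H_f(L(\lambda))$ is nonzero by Lemma \ref{compare}(1) and Theorem \ref{DS}(2). By parts (1) and (3) of that theorem, its lowest conformal weight is at least $h_\lambda-(\lambda,x_f)$. This bound tends to infinity with $|\lambda|$, so $\Lambda$ is finite. Proposition \ref{simple}(1) now gives $\cL(\g)=\{\g\}$, and $L_\g$ is quasi-lisse.
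\end{proof}

\subsection{Uniqueness of the Levi subalgebra}
Here we use the fusion rules.

\begin{prop}\label{unique}
All minimal members of $\cL(\g)$ are conjugate.
\end{prop}

\begin{proof}
We use induction on the rank of $\g$. Suppose that $\fl_1$ and $\fl_2$ are minimal, standard and not conjugate. Both are then proper.

Let $C_1\subset\h_\RR$ be the union of the spaces $\fz(\fl)_\RR$, over the conjugates $\fl\supset\h$ of $\fl_1$. Let $C_2$ be the corresponding union over all other minimal members containing $\h$. Each $C_i$ is stable under the Weyl group and under $-1$, and
\[
X_\g\cap\h_\RR=C_1\cup C_2.
\]

We claim that $C_1\cap C_2=\{0\}$. A nonzero point of the intersection has a proper centralizer $\fm\in\cL(\g)$, which contains two non-conjugate minimal members. By Corollary \ref{trans}, these give two non-conjugate minimal members of $\cL(\fm')$. This contradicts the induction hypothesis.

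Choose closed cones $\Gamma_1$ and $\Gamma_2$ that meet only at $0$, with $C_i\setminus\{0\}$ in the interior of $\Gamma_i$. Choose fundamental weights $\omega_i\in\fz(\fl_i)$. By Lemma \ref{compare}(3), there is $R>0$ such that:
\begin{itemize}
\item[(a)] every $\nu\in\Lambda$ with $|\nu|\ge R$ lies in $\Gamma_1$ or $\Gamma_2$;
\item[(b)] a point of $\Gamma_1$ and a point of $\Gamma_2$, both of norm at least $R$, are more than $|\omega_2|$ apart.
\end{itemize}

Let $\lambda$ be any positive integer multiple of $\omega_1$ with $|\lambda|\ge R$. By Proposition \ref{simple}(1), we can form the nonzero objects
\[
Y_j=L(\lambda)\boxtimes L(j\omega_2),\qquad j\ge0.
\]
By \eqref{step}, the highest weights of the summands of $Y_j$ lie within $|\lambda|$ of $j\omega_2$. Fix $j$ so large that they all lie in $\Gamma_2$ and have norm at least $R$, and choose one of them, $\nu_j$.

By Proposition \ref{simple}(3), $Y_{i+1}$ is a summand of $Y_i\boxtimes L(\omega_2)$. Working downwards from $j$ and using \eqref{step}, we find summands $L(\nu_i)\subset Y_i$ with
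\[
\nu_0=\lambda,\qquad|\nu_{i+1}-\nu_i|\le|\omega_2|.
\]
This chain starts in $\Gamma_1$ and ends in $\Gamma_2$. By (a) and (b), we have $|\nu_i|<R$ for some $i$.

Put $\omega_2^*=-w_0\omega_2\in C_2$, where $w_0$ is the longest element of the Weyl group. From $E^{\nu_i}\subset E^\lambda\otimes E^{i\omega_2}$ we get $E^\lambda\subset E^{i\omega_2^*}\otimes E^{\nu_i}$. Hence $|\lambda-i\omega_2^*|<R$.

Thus every large multiple of $\omega_1$ lies within $R$ of the closed cone $C_2$. This forces $\omega_1\in C_1\cap C_2$, a contradiction.
\end{proof}

\subsection{The associated variety}
We can now prove the first main result.

\begin{theorem}\label{main}
Up to conjugacy, there is a unique Levi subalgebra $\fl$ such that $L_{\fl'}$ is quasi-lisse and $\fz(\fl)\subset X_\g$. For this $\fl$,
\[
X_\g=\ov{G\cdot\big(\fz(\fl)+X_{\fl'}\big)},\qquad\dim X_\g=\dim\g-\dim\fl'+\dim X_{\fl'}.
\]
If $X_{\fl'}$ is irreducible or equidimensional, then so is $X_\g$.
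\end{theorem}

\begin{proof}
The first statement follows from Corollary \ref{trans} and Proposition \ref{unique}. The set $\fl^\circ$ meets $\fz(\fl)+X_{\fl'}$ in a dense subset. So Proposition \ref{simple}(2) shows that $X_\g$ contains the stated closure.

Conversely, let $Y$ be an irreducible component of $X_\g$. Consider the points of $Y$ that lie on no other component, and whose semisimple parts have centralizers of the least dimension occurring on $Y$. They form a dense open subset. Let $s+e$ be the Jordan decomposition of such a point, and let $\fm$ be the centralizer of $s$. Then $\fm\in\cL(\g)$ and $s+e\in\fm^\circ$, so $e\in X_{\fm'}$.

Let $Z$ be a component of $X_{\fm'}$ through $e$. For $y$ in a neighborhood of $e$ in $Z$, the point $s+y$ lies in $\fm^\circ\cap X_\g$ and on no component other than $Y$. The centralizer of its semisimple part $s+y_s$ is the centralizer of $y_s$ in $\fm$. By minimality of the dimension, $y_s=0$.

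Hence $Z$ consists of nilpotent elements, and $L_{\fm'}$ is quasi-lisse by Proposition \ref{nilp}. So $\fm$ is conjugate to $\fl$, and $s+e\in G\cdot(\fz(\fl)+X_{\fl'})$. This proves the formula for $X_\g$.

The other statements follow because $G\times^{G_\fl}\fl^\circ\to\g$ is \'etale, where $G_\fl$ is the Levi subgroup.
\end{proof}

\section{$L_k(\fsl_n)$ and further examples}
It remains to find the Levi subalgebra of Theorem \ref{main}. We do this by comparing the growth of characters.

\subsection{Growth of characters}
For $u>0$ put
\[
\ch_\g(u)=\sum_m\dim(L_\g)_{(m)}\,e^{-mu},\qquad
\delta(\g)=\dim\g-\limsup_{u\to0^+}\frac{6u}{\pi^2}\log\ch_\g(u).
\]

\begin{prop}\label{growth}
For every Levi subalgebra $\fl$ we have $\delta(\fl')\le\delta(\g)$. Equality holds if $\fl\in\cL(\g)$.
\end{prop}

\begin{proof}
Assume that $\fl$ is proper and standard, and use the notation of Section \ref{local}. Let $d(n)$ be the dimension of the part of $W(0,L_{\fl'})$ of depth at most $n$. The generating function of this module by depth is
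\begin{align*}
Z(u)&=u\int_0^\infty d(n)e^{-nu}\,dn\\
&=\ch_{\fl'}(u)\prod_{m\ge1}\Big((1-e^{-mu})^{-\dim\fz(\fl)}\\
&\qquad\qquad\times\prod_{\alpha\in\Delta(\fn)}(1-e^{-(m-1+(\alpha,x))u})^{-1}(1-e^{-(m-(\alpha,x))u})^{-1}\Big).
\end{align*}
For $c>0$, the logarithm of $\prod_{m\ge0}(1-e^{-(m+c)u})^{-1}$ is asymptotic to $\pi^2/6u$. Since $2\dim\fn+\dim\fz(\fl)=\dim\g-\dim\fl'$, we obtain
\begin{equation}\label{Z}
\limsup_{u\to0^+}\frac{6u}{\pi^2}\log Z(u)=\dim\g-\delta(\fl').
\end{equation}

Let $B$ be the image of $V_\g$ in $W(0,L_{\fl'})$. It surjects onto $L_\g$. Each $B_{(m)}$ is a finite-dimensional $\g$-module, so $x$ has trace zero on it. By convexity, $\dim B_{(m)}\le\tr_{B_{(m)}}e^{ux}$. Summing over $m$ gives $\ch_\g(u)\le Z(u)$, and so $\delta(\fl')\le\delta(\g)$.

Now let $\fl\in\cL(\g)$. For $n\ge1$ take $\zeta=\lceil Cn^2\rceil\zeta_0$. By Lemma \ref{generate} and Proposition \ref{simple}, the part of $W(\zeta,L_{\fl'})$ of depth at most $n$ lies in $L(\zeta)$. By \eqref{range}, it lies in levels at most $n/(1-\varepsilon)$.

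The number $\dim E^\zeta$ is bounded by a polynomial in $n$. So Lemma \ref{compare}(2) gives constants $A,A'$ such that, for all $n\ge0$ and $v>0$,
\[
d(n)\le A'(1+n)^A\sum_{m\le n/(1-\varepsilon)}\dim(L_\g)_{(m)}
\le A'(1+n)^A\,e^{nv/(1-\varepsilon)}\ch_\g(v).
\]
Take $v=(1-2\varepsilon)u$ and integrate. This gives
\[
Z(u)\le O(u^{-A})\,\ch_\g\big((1-2\varepsilon)u\big).
\]
By \eqref{Z}, $\dim\g-\delta(\fl')\le(\dim\g-\delta(\g))/(1-2\varepsilon)$. Since $\varepsilon$ can be taken arbitrarily small, $\delta(\fl')\ge\delta(\g)$.
\end{proof}

We use the following known results. Suppose that $\g$ is simple and simply-laced, and that $k+h^\vee=p/q$ with $p\ge h^\vee$, so that $k$ is admissible. By the asymptotics of Kac and Wakimoto \cite{KW}, the upper limit defining $\delta(\g)$ is a limit, and
\begin{equation}\label{KW}
\delta(\g)=\frac{h^\vee\dim\g}{pq}.
\end{equation}
In particular, $\delta$ is additive over such factors.

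For $\g=\fsl_m$ and $p\ge m$, the associated variety is $\{x\in\fsl_m:x^q=0\}$ \cite{Ar}. For $p<m$, the algebra $L_{-m+p/q}(\fsl_m)$ is not quasi-lisse \cite[Thm.~1.1]{ADS}.

\subsection{The associated variety of $L_k(\fsl_n)$}
Let $\mathbb{O}_m$ be the dense orbit in $\{x\in\fsl_m:x^q=0\}$. Its partition $\sigma_m$ has $\lfloor m/q\rfloor$ parts equal to $q$, followed by the remainder of $m$ modulo $q$.

\begin{theorem}\label{typeA}
Let $k=-n+p/q$ with $p,q$ coprime positive integers, and write $n=ap+b$ with $0\le b<p$. Let $\fl\subset\fsl_n$ be the Levi subalgebra with $a$ blocks of size $p$ and one block of size $b$, the last omitted if $b=0$. Then
\[
X_{L_k(\fsl_n)}=\ov{G\cdot\big(\fz(\fl)+\mathbb{O}_p^{\,a}\times\mathbb{O}_b\big)}.
\]
In particular, this variety is irreducible.
\end{theorem}

\begin{proof}
Let $m_1,\dots,m_r$ be the block sizes of the Levi subalgebra in Theorem \ref{main}. Its affine vertex algebra is $\bigotimes_iL_{-m_i+p/q}(\fsl_{m_i})$. This is quasi-lisse, so $m_i\le p$ for all $i$.

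By Proposition \ref{growth} and \eqref{KW}, the $m_i$ maximize
\[
\sum_i\frac{m_i^3-m_i}{pq}
\]
among the partitions of $n$ with parts at most $p$. If a partition has two parts with $p>m\ge m'>0$, then replacing them by $m+1$ and $m'-1$ increases this sum. So at most one part is less than $p$, and the partition is $(p^a,b)$.

All the factors are admissible, so $X_{\fl'}$ is the closure of $\mathbb{O}_p^{\,a}\times\mathbb{O}_b$. Theorem \ref{main} now gives the result.
\end{proof}

The largest nilpotent orbit of $\fsl_n$ on which $(\ad x)^{2p}=0$ has partition $(p^a,b)$. Its Bala--Carter Levi subalgebra is $\fl$, in agreement with \cite{SYZ1,SYZ2}.

\begin{cor}\label{reduction}
In the setting of Theorem \ref{typeA}, $H_f(L_k(\fsl_n))\ne0$ if and only if the partition of $f$ is dominated by the componentwise sum $a\sigma_p+\sigma_b$.
\end{cor}

\begin{proof}
The nilpotent elements of the closure in Theorem \ref{typeA} form the closure of the orbit induced from $\mathbb{O}_p^{\,a}\times\mathbb{O}_b$ \cite{Bo}. Induction in type $A$ adds partitions \cite[Sec.~7.2]{CM}. Now apply Theorem \ref{DS}(2).
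\end{proof}

\subsection{More examples}\label{examples}
The same method applies whenever all the competing Levi subalgebras have admissible levels. In each case below, $X_{\fl'}$ is a product of the orbit closures computed in \cite{Ar}. So Theorem \ref{main} gives an explicit irreducible variety.

\begin{exam}
Let $k+h^\vee=p/q$ with any $q$ coprime to $p$, and let $(\g,p)$ be as in the table. By \cite[Thm.~1.1]{ADS}, every quasi-lisse $L_{\fl'}$ has admissible factors. These are of type $A_1$ if $p=2$, and of type $A_1$ or $A_2$ if $p=3$. For $E_6$ and $p=8$, the quasi-lisse cases are exactly the proper Levi subalgebras. Maximizing the sum of the numbers \eqref{KW} gives:
\[
\begin{array}{c|ccc}
 & p=2 & p=3 & p=8\\ \hline
E_6 & 3A_1 & 2A_2+A_1 & D_5\\
E_7 & 4A_1 & 2A_2+A_1 & \\
E_8 & 4A_1 & 2A_2+2A_1 &
\end{array}
\]
\end{exam}

\begin{exam}
Let $\g=G_2$ and $k+4=p/q$. By \cite[Thm.~1.1]{ADS}, the levels that are not quasi-lisse are $p=1$, and $p=2$ with $3\mid q$. The Levi subalgebras of a long and a short root have shifted levels $p/q$ and $3p/q$.

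If $p=1$ and $3\mid q$, neither is quasi-lisse, so $\fl=\h$. If $p=1$ and $3\nmid q$, only the short one is quasi-lisse, and its $\delta$ is positive. If $p=2$ and $3\mid q$, their values of $\delta$ are $3/q$ and $9/q$. So in the last two cases $\fl$ is the Levi subalgebra of a short root.
\end{exam}

\section{Appendix}

\subsection{Proof of Lemma \ref{etale}}
Let $\varphi$ be the functional on $T$ given by the point $(0,y)$. By (W2), $\varphi\circ\Phi=\varphi_y$. We must show that $\varphi$ kills $\Phi(N)$ if and only if it kills the ideal generated by $\Phi(N)$. The second condition says precisely that $y'\in X_{Q_\fl}$.

We first define filtrations. Let $A$ be $V_\g$ or $T$, with the functional $\varphi_y$ or $\varphi$. Replace each free generator $a$ by $\tilde a=a-c\one$, where $c$ is the value of the functional at $a$. Give the mode $\tilde a_n$, the coefficient of $z^{-n-1}$, the order $-3n-2$. Give scalars the order $0$. Let $A^r$ be the span of the monomials in creation modes, applied to $\one$, of total order at least $r$.

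The commutator $[\tilde a_m,\tilde b_n]$ is a combination of modes $\tilde c_{m+n}$ and of scalars, and the scalars occur only for $m+n\in\{-1,0\}$. Each of these terms has order greater than $-3(m+n)-4$, which is the sum of the orders of $\tilde a_m$ and $\tilde b_n$.

By the PBW theorem, $\tilde a_nA^r\subset A^{r-3n-2}$, and $\operatorname{gr}A$ is the polynomial algebra on the creation modes. Induction with the iterate formula then gives
\begin{equation}\label{order}
u_nA^r\subset A^{r+s-3n-3}\qquad(u\in A^s).
\end{equation}
The space $A^1$ is the kernel of the functional. The space $A^1/A^2$ is the cotangent space of $\operatorname{Spec}A/C_2(A)$ at the given point.

Since $y\in\fl^\circ$, property (W2) says that $\Phi$ induces an isomorphism $V_\g^1/V_\g^2\to T^1/T^2$. By \eqref{order}, $\Phi$ preserves the filtrations. On the associated graded algebras it is an invertible linear change of the polynomial generators. Hence
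\[
T=\Phi(V_\g)+T^r\qquad\text{for every }r.
\]

Now suppose that $\varphi(\Phi(N))=0$. By skew-symmetry, the ideal generated by $\Phi(N)$ is spanned by the vectors $\Phi(u)_nw$ with $u\in N$ and $w\in T$. Write $w=\Phi(v)+w'$ with $w'\in T^r$ and $r\ge3n+4$. Then
\[
\Phi(u)_nw=\Phi(u_nv)+\Phi(u)_nw'.
\]
The first term lies in $\Phi(N)$, and the second lies in $T^1$ by \eqref{order}. So $\varphi$ kills both. The converse is immediate. \qed

\end{document}
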